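\documentclass{amsart}
\usepackage{amssymb}

\def\bR{\mathbf{R}}
\def\bZ{\mathbf{Z}}
\def\bT{\mathbf{T}}
\def\bL{\mathbf{L}}
\def\bH{\mathbf{H}}
\def\bE{\mathbf{E}}
\def\one{\mathbf{1}}
\def\cA{\mathcal{A}}
\def\cB{\mathcal{B}}
\def\cD{\mathcal{D}}
\def\cE{\mathcal{E}}
\def\cH{\mathcal{H}}
\def\cK{\mathcal{K}}
\def\cR{\mathcal{R}}
\def\cV{\mathcal{V}}
\def\fd{\mathfrak{d}}
\def\la{\langle}
\def\ra{\rangle}
\newcommand{\Tr}{\operatorname{trace}}
\newcommand{\Div}{\operatorname{div}}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\MK}{\operatorname{dist_{MK}}}
\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Def}[Thm]{Definition}

\begin{document}

\title[Classical Limit in the Thermodynamic Regime]{The Classical Limit of the Schr\"odinger Equation\\ in the Thermodynamic Regime}
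\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study $N$ quantum particles at fixed density, interacting through an unscaled pair potential with a singular core, such as the Lennard-Jones potential. We prove that the Schr\"odinger dynamics approaches Newton's dynamics as $\hbar\to0$, uniformly in $N$, (1) on every bounded time interval and in any dimension for thermal configurations of arbitrary temperature and density, (2) on every bounded time interval for data far from equilibrium in dimensions $1$ and $2$, and (3) on a short time interval independent of $N$ for such data in higher dimension. For wave packets, the error per particle is $\hbar^{1/2-o(1)}$, whatever the statistics. The proofs use the couplings between classical and quantum states of Golse and Paul, with a cost that ignores particle labels. The only a priori information needed on the quantum solution is the conservation of energy.
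\end{abstract}


\maketitle

\section{Introduction}

Take $N\ge2$ identical particles in the periodic box $\bT=\bR^d/L\bZ^d$, interacting through a pair potential $V$ which is not rescaled with $N$. In molecular units, their wave function solves
\be\label{Schr}
i\hbar\partial_t\Psi=\cH\Psi\,,\qquad\cH:=-\tfrac12\hbar^2\sum_{j=1}^N\Delta_{y_j}+U(Y)\,,\qquad U(Y):=\sum_{i<j}V(y_i-y_j)\,.
\ee
The dimensionless parameter $\hbar$ is small when the particles are heavy. Bulk matter corresponds to the \emph{thermodynamic regime}, where $N$ and $L$ tend to infinity at fixed density $N/L^d$. Classical statistical mechanics and molecular dynamics replace (\ref{Schr}) with Newton's equations
\be\label{Newton}
\dot x_k=\xi_k\,,\qquad\dot\xi_k=-\sum_{l\ne k}\nabla V(x_k-x_l)\,,
\ee
or with the associated Liouville equation. In applications $\hbar$ is only moderately small, while $N$ is enormous. The problem addressed here is whether the error per particle made in this replacement vanishes with $\hbar$ \emph{uniformly in $N$}.

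For fixed $N$, the classical limit is well understood, by coherent states \cite{Hepp} or by Wigner measures \cite{LP}, including for some singular potentials \cite{AFFGP}. These results give no uniformity in $N$. Golse and Paul \cite{GP} obtained a uniform estimate in the mean-field scaling, where $V$ is multiplied by $1/N$, assuming that $\nabla V$ is Lipschitz continuous. Their idea, which extends \cite{Dob,GMP}, is to couple the classical and the quantum state, to propagate the coupling by both dynamics at once, and to apply Gronwall's lemma to the mean of an operator-valued cost. Singular forces have since been reached in joint mean-field and classical limits, for monokinetic data in \cite{GP2} and for mixed fermionic states in \cite{CLS}. In these works the interaction is again of strength $1/N$, and individual collisions disappear in the limit. Classical limits in infinite volume are known for lattice spin systems \cite{FKL}, where each spin is bounded and never changes neighbors. We know of no earlier result for a continuous fluid in the thermodynamic regime.

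The argument of \cite{GP} rests on a bound for the Hessian of $U$ that is independent of $N$. At fixed density this bound fails even for smooth $V$, since particles can cluster. For the Lennard-Jones potential there is a second difficulty: the force, of order $|y_i-y_j|^{-13}$, is not controlled by the energy, of order $|y_i-y_j|^{-12}$. Yet the energy is the only quantity under control on the quantum side.

Our first main result, Theorem \ref{T-Stab}, overcomes both difficulties. It bounds the cost of the propagated coupling, uniformly in $N$, in terms of the initial error and of the fraction of the energy carried by very energetic \emph{classical} particles. The quantum problem is thereby reduced to a tail estimate for (\ref{Newton}).

Our second and third results supply this tail estimate, and are therefore unconditional. Theorem \ref{T-Eq} treats configurations drawn from a Gibbs measure, in any dimension and any thermodynamic phase, up to times which diverge as $\hbar\to0$. Theorem \ref{T-Neq} treats data far from equilibrium, for all times if $d\le2$ and for a short time if $d\ge3$. We do not reach long times far from equilibrium in dimension $3$. The missing estimate is purely classical, and is of the kind needed to construct the nonequilibrium dynamics of infinitely many particles. To our knowledge, that construction is available globally in time for singular potentials only if $d\le2$ \cite{FD}, and requires a bounded potential if $d=3$ \cite{CMP}.

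The next section contains the definitions and the statements. Each of the remaining sections proves one theorem.

\section{Main Results}

\subsection{From the Schr\"odinger Equation to the Liouville Equation at Fixed Density}

Throughout, $L\ge10$ is an integer, $0<\hbar\le1$, and $|x|$ is the distance from $x\in\bT$ to $0$. We fix exponents $p>\max(2,d)$ and $\gamma>d$, and set
$$
\omega(x):=|x|^{-p}\one_{|x|\le1}+|x|^{-\gamma}\one_{|x|>1}\,,\qquad\kappa(x):=(1+|x|)^{-\gamma}\,,\qquad\alpha:=\tfrac12+\tfrac1p<1\,.
$$
The potential $V\in C^3(\bT\setminus\{0\})$ is real and even, and for some $A\ge1$ it satisfies
\be\label{HypV}
\begin{aligned}
|\nabla^iV(x)|&\le A\,\omega(x)\min(1,|x|)^{-i}&&\hbox{ for }i=0,1,2,3\,,\\
V(x)&\ge A^{-1}|x|^{-p}-A&&\hbox{ for }|x|\le1\,.
\end{aligned}
\ee
In dimension $d\le3$, the periodization of $|x|^{-12}-|x|^{-6}$ satisfies (\ref{HypV}) with $p=12$, $\gamma=6$, and $A$ independent of $L$.

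The operator $\cH$ on $L^2(\bT^N)$ is defined by its closed quadratic form, with domain
$$
\cV:=\Big\{\psi\in H^1(\bT^N)\hbox{ s.t. }\int\sum_{i<j}\omega(y_i-y_j)|\psi|^2dY<\infty\Big\}\,.
$$
A quantum state is a nonnegative operator of trace one. It evolves according to $R(t)=e^{-it\cH/\hbar}R^{in}e^{it\cH/\hbar}$. A classical state is a probability measure on the set of configurations $Z=(X,\Xi)=(z_1,\ldots,z_N)$, where $z_k=(x_k,\xi_k)\in\bT\times\bR^d$ and the $x_k$ are distinct. Since $\bH(Z):=\frac12|\Xi|^2+U(X)$ is conserved, (\ref{Newton}) defines a global flow $Z\mapsto Z(t)$. The image $F(t)$ of a classical state $F^{in}$ under this flow solves the Liouville equation.

Fix a real function $\phi\in C_c^\infty(B(0,1))$ with $\|\phi\|_{L^2}=1$. The wave packet of width $s\le1$ centered at $z=(x,\xi)$ is
$$
\phi_z^s(y):=s^{-d/2}\phi((y-x)/s)\,e^{i\xi\cdot(y-x)/\hbar}\,.
$$
We set $|Z\ra:=\bigotimes_k\phi^{\sqrt\hbar}_{z_k}$. The Husimi transform of a quantum state $R$ is the probability density
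$$
\widetilde W_\hbar[R](Z):=(2\pi\hbar)^{-dN}\la Z|R|Z\ra\,.
$$
Two configurations are compared by matching their particles in the best possible way:
$$
\fd(Z,Z')^2:=\min_{\sigma\in\mathfrak S_N}\frac1N\sum_{k=1}^N\min\big(1,|z_k-z'_{\sigma(k)}|^2\big)\,.
$$
Lengths are measured here in molecular units, and are not divided by $L$. We denote by $\MK$ the Monge-Kantorovich distance of exponent $2$ built on $\fd$.

The next definition is that of \cite{GP}, normalized so as to allow singular measures.

\begin{Def}
A coupling of a classical state $F$ and a quantum state $R$ is a measurable map $Z\mapsto Q(Z)$, with values in the set of quantum states, such that $\int Q(Z)F(dZ)=R$.
\end{Def}

\begin{Def}
The cost operator and the associated pseudo-distance are
$$
c_\hbar(Z):=\int\fd(Z,Z')^2\,|Z'\ra\la Z'|\frac{dZ'}{(2\pi\hbar)^{dN}}\,,\quad E_\hbar(F,R)^2:=\inf_Q\int\Tr(c_\hbar(Z)Q(Z))F(dZ)\,,
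$$
where $Q$ runs through the couplings of $F$ and $R$.
\end{Def}

Positive constants $C,c$ may depend on $d,p,\gamma,A,\phi$ and on the parameters $K,\beta$ of the statement at hand. \emph{They never depend on $N$, $L$ or $\hbar$.} The following theorem shows that $E_\hbar$ controls the microscopic structure of the fluid, for instance its pair correlations.

\begin{Thm}\label{T-Pty}
Let $F$ be a classical state and $R$ a quantum state.

\noindent
(1) One has $\MK(F,\widetilde W_\hbar[R])\le E_\hbar(F,R)\le1$.

\noindent
(2) Assume that $p\ge2d$, and that $\int\bH\,dF\le KN$ and $\Tr(\cH R)\le KN$. Let $o(z,z')$ be $1$-Lipschitz, bounded by $1$, and equal to $0$ for $|x-x'|>K$. Then $O(Z):=\frac1N\sum_{k,l}o(z_k,z_l)$ satisfies
$$
\Big|\int O\,dF-\int O\,\widetilde W_\hbar[R]\,dZ\Big|\le CE_\hbar(F,R)\,.
$$
\end{Thm}

Let $Q$ be a coupling of $F^{in}$ and $R^{in}$. Then $Z(t)\mapsto e^{-it\cH/\hbar}Q(Z)e^{it\cH/\hbar}$ is a coupling of $F(t)$ and $R(t)$, whose cost is
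$$
\cE_Q(t):=\int\Tr\big(c_\hbar(Z(t))\,e^{-it\cH/\hbar}Q(Z)e^{it\cH/\hbar}\big)F^{in}(dZ)\,.
$$
This quantity measures how well the quantum system follows each individual Newtonian trajectory. All our estimates bear on $\cE_Q$, and they pass to the states themselves since
$$
\MK(F(t),\widetilde W_\hbar[R(t)])^2\le E_\hbar(F(t),R(t))^2\le\cE_Q(t)\,.
$$

The basic example is as follows. Given $Z$, set
$$
d_k:=\min\Big(1,\min_{l\ne k}|x_k-x_l|\Big)\,,\qquad s_k:=\min(\sqrt\hbar,d_k/4)\,.
$$
Let $\psi_Z$ be the product $\bigotimes_k\phi^{s_k}_{z_k}$, or its normalized symmetrization (bosons), or its normalized antisymmetrization (fermions). We call $Q(Z)=|\psi_Z\ra\la\psi_Z|$ the \emph{wave packet coupling} of $F^{in}$ and $R^{in}:=\int Q\,dF^{in}$.

Finally, we introduce the energy tail of the classical solution on $[0,T]$. Set
$$
e_k:=|\xi_k|^2+\sum_{l\ne k}\omega(x_k-x_l)\,,\qquad e_k^*:=\max_{0\le t\le T}e_k(Z(t))\,,
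$$
and
$$
\tau_T(M):=\frac1N\int\sum_{k=1}^Ne_k^*\one_{e_k^*>M}\,F^{in}(dZ)\,.
$$

\begin{Thm}\label{T-Stab}
Let $V$ satisfy (\ref{HypV}), and let $Q$ be a coupling of $F^{in}$ and $R^{in}$. Consider either of the following situations.

\noindent
(a) $Q$ is the wave packet coupling, and $\delta:=\hbar$.

\noindent
(b) $Q$ is arbitrary, one has $\int\bH\,dF^{in}\le KN$ and $\Tr(\cH R^{in})\le KN$, and
$$
\delta:=\cE_Q(0)^{1/2}+\frac1N\Big(\Tr(\cH R^{in})-\int\bH\,dF^{in}\Big)_++\sqrt\hbar\,.
$$
Then, for all $M\ge1$ and $0\le t\le T$,
\be\label{Stab}
\cE_Q(t)\le Ce^{CM^\alpha t}\big(M^2\delta+\tau_T(M)\big)\,,
\ee
where $C$ is also independent of $M$ and $T$.
\end{Thm}

Since $\alpha<1$, an exponential tail beats the amplification factor in (\ref{Stab}). In the next two statements, $Q$ and $\delta$ are as in (a) or (b), and
$$
\ell:=\ln(e+1/\delta)\,.
$$

\subsection{Thermal Configurations}

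\begin{Thm}\label{T-Eq}
Let $V$ satisfy (\ref{HypV}), let $\beta>0$, and assume that $K^{-1}\le N/L^d\le K$. Let $F^{in}$ be the Gibbs measure, with density proportional to $e^{-\beta\bH}$. Then
$$
\cE_Q(t)\le C\delta\,\ell^2\exp(Ct\ell^\alpha)\qquad\hbox{ for all }t\ge0\,.
$$
\end{Thm}

Thus wave packets centered on a typical configuration of a gas, a liquid or a solid follow Newton's equations, with a root mean square error per particle at most $\hbar^{1/2-o(1)}$. Up to the $o(1)$, this is the width of the packets. The error still tends to $0$ for $t\le c|\ln\hbar|^{1-\alpha}$, where $1-\alpha=5/12$ for the Lennard-Jones potential.

\subsection{Data Far from Equilibrium}

Let $\bL:=(\bZ/L\bZ)^d$. We write $\square_a:=a+[-\frac12,\frac12)^d$ for $a\in\bL$, and $\square_\cA:=\bigcup_{a\in\cA}\square_a$. We assume that $N\ge L^d/K$ and that, for every $\cA\subset\bL$,
\be\label{Ruelle}
\int\exp\Big(\frac1K\sum_{x_k\in\square_\cA}\Big(1+|\xi_k|^2+\sum_{l\ne k}\frac{\one_{|x_k-x_l|\le1}}{|x_k-x_l|^p}\Big)\Big)F^{in}(dZ)\le e^{K|\cA|}\,.
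\ee
This is a bound in the spirit of Ruelle's \cite{Ruelle}, with no smallness condition. It holds for large $K$ if the positions are arbitrary but uniformly separated, and the velocities are conditionally independent Gaussian vectors with arbitrary bounded means and variances. Zero variance is allowed. It also holds if $F^{in}$ is symmetric and, for all $n$, its $n$-particle marginal is at most
$$
(C/N)^n\exp\Big(-c\sum_{k\le n}|\xi_k|^2-c\sum_{k<l\le n}|x_k-x_l|^{-p}\one_{|x_k-x_l|\le1}\Big)\,.
$$
Indeed, summing over the possible sets of particles within distance $1$ of $\square_\cA$ then bounds the left side of (\ref{Ruelle}) by $\sum_n(C|\cA|)^n/n!$.

\begin{Thm}\label{T-Neq}
Let $V$ satisfy (\ref{HypV}) with $p\ge2d$, let $N\ge L^d/K$, and let $F^{in}$ satisfy (\ref{Ruelle}). There is $T_*\in(0,\infty]$, depending only on $d,p,\gamma,A,K$, such that for each $T<T_*$
$$
\cE_Q(t)\le C_T\,\delta\,\ell^2\exp(C_Tt\ell^\alpha)\qquad\hbox{ for }0\le t\le T\,.
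$$
If $d\le2$, one can take $T_*=\infty$.
\end{Thm}

\subsection{Remarks}

The Coulomb potential does not satisfy (\ref{HypV}). Also, Theorem \ref{T-Eq} concerns quantum states coupled at small cost to the classical Gibbs measure. We do not claim that the quantum Gibbs state is one of them.

The new idea in Theorem \ref{T-Stab} is to regard a single classical configuration as a monokinetic fluid. The classical particles of energy at most $M$ are well separated, so their velocities extend to a Lipschitz vector field $u$ on $\bT$. Each quantum particle is compared with this one field, rather than with the classical particle bearing the same label. The singular force then enters only through $(u(y_i)-u(y_j))\cdot\nabla V(y_i-y_j)$, which is no more singular than $V$. The functional obtained in this way is a modulated energy in the sense of Brenier \cite{Brenier}. The same cancellation is used for macroscopic velocity fields in \cite{Serfaty,GP2}, and an energy modulated around one Newtonian trajectory appears in \cite{BJ}. Optimizing over $M$ is a device of Yudovich's type.

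On the classical side, the use of stationarity in Theorem \ref{T-Eq} goes back to \cite{Lanford,MPP}. The case $d\le2$ of Theorem \ref{T-Neq} adapts the local energy estimate of Fritz and Dobrushin \cite{FD}. The short time bound for $d\ge3$ appears to be new. It measures energy on connected sets, as in the theory of greedy lattice animals \cite{CGGK}, and unlike Sinai's cluster dynamics \cite{Sinai} it requires neither equilibrium nor low density.

\section{Proof of Theorem \ref{T-Pty}}

\subsection{Preliminaries}

We collect a few facts that will be used throughout the paper. Let $r\le1$. If the points of a set $X\subset\bT$ are at mutual distance at least $r$, a ball of radius $s\ge r$ contains at most $C(s/r)^d$ of them. Since $p,\gamma>d$, a dyadic decomposition gives
\be\label{Sep}
\sum_{x\in X,\ |x-y|\ge r}\omega(x-y)\le Cr^{-p}\qquad\hbox{ for all }y\in\bT\,.
\ee

Let $n_a$ be the number of particles of an arbitrary configuration in $\square_a$. If $n_a$ is large, cut $\square_a$ into at most $n_a/2$ cubes of diameter at most $Cn_a^{-1/d}$. At least half of the particles share their cube with another one. Hence, for all values of $n_a$,
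\be\label{Super}
n_a^{1+p/d}\le C\sum_{x_k\in\square_a}\Big(1+\sum_{l\ne k}|x_k-x_l|^{-p}\one_{|x_k-x_l|\le1/2}\Big)\,.
\ee
By (\ref{HypV}), one has $V\ge A^{-1}\omega-C\kappa$. Moreover $\sum_{k,l}\kappa(x_k-x_l)\le C\sum_an_a^2$. Since $1+p/d>2$, this last sum is absorbed by means of (\ref{Super}), and
\be\label{Stable}
U(X)\ge c\sum_{k<l}\omega(x_k-x_l)-CN\,.
\ee

Next set $\eta_j:=-i\hbar\nabla_{y_j}$ and $\phi_x(y):=\hbar^{-d/4}\phi((y-x)/\sqrt\hbar)$. Let $\psi\in H^1(\bT^N)$ be normalized, and let $Z'=(X',\Xi')$ be distributed according to its Husimi transform. By Plancherel's theorem, this transform is, for fixed $X'$, the momentum density of $\prod_j\phi_{x'_j}(y_j)\psi(Y)$, viewed as a compactly supported function on $\bR^{dN}$. Therefore $X'$ can be realized together with a variable $Y$ of law $|\psi|^2dY$ in such a way that
\be\label{H1}
|x'_j-y_j|\le\sqrt\hbar\qquad\hbox{ for all }j\,.
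\ee
Moreover, for each Lipschitz vector field $u$,
\be\label{H2}
\begin{aligned}
\bE|\xi_j'-u(x'_j)|^2&=\int_\bT\|(\eta_j-u(x))(\phi_x(y_j)\psi)\|^2dx\\
&\le3\|(\eta_j-u(y_j))\psi\|^2+C\hbar(1+\|\nabla u\|_{L^\infty}^2)\,.
\end{aligned}
\ee
Since $\phi$ is real, $\bE[u(x'_j)\cdot\xi'_j]=\mathrm{Re}\la\psi|\tilde u(y_j)\cdot\eta_j\psi\ra$ with $\tilde u:=\int u(x)\phi_x^2dx$. Hence
\be\label{H3}
\big|\bE[u(x'_j)\cdot\xi'_j]-\mathrm{Re}\la\psi|u(y_j)\cdot\eta_j\psi\ra\big|\le\sqrt\hbar\,\|\nabla u\|_{L^\infty}\|\eta_j\psi\|\,.
\ee
These facts extend to mixed states by taking convex combinations.

\subsection{Proof of (1)}

If $Q$ is a coupling of $F$ and $R$, the measure
$$
\Pi(dZdZ'):=F(dZ)\widetilde W_\hbar[Q(Z)](Z')dZ'
$$
has marginals $F$ and $\widetilde W_\hbar[R]$. Its cost is $\int\fd^2d\Pi=\int\Tr(c_\hbar Q)dF$, which is at most $1$. Minimizing over $Q$ proves (1).

\subsection{Proof of (2)}

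Relabel $Z'$ by an optimal permutation, and set $\epsilon_k:=\min(1,|z_k-z_k'|)$. Let $\nu_k$ be the number of indices $l$ with $|x_k-x_l|\le K$, and define $\nu'_k$ likewise from $X'$. Then
$$
|O(Z)-O(Z')|\le\frac4N\sum_k\epsilon_k(\nu_k+\nu'_k)\le C\fd(Z,Z')\Big(\frac1N\sum_k(\nu_k^2+\nu_k'^2)\Big)^{1/2}\,.
$$
By (\ref{Super}), (\ref{Stable}) and the assumption $p\ge2d$, the mean of $\sum_k\nu_k^2\le C\sum_an_a^3$ is at most $CN$. By (\ref{H1}), the same argument applied to $Y$ bounds the mean of $\sum_k\nu_k'^2$. We conclude by integrating against $\Pi$, applying the Cauchy-Schwarz inequality, and minimizing over $Q$.

\section{Proof of Theorem \ref{T-Stab}}

Since $\tau_T$ is nonincreasing, it is enough to consider $M\ge M_0$, with $M_0$ a large constant. Set
$$
r:=M^{-1/p}\,,\qquad\Gamma:=M^{1/2}/r=M^\alpha\,,\qquad\rho:=\theta r\,.
$$
The constants $M_0$ and $\theta\le\frac18$ are chosen in Lemma \ref{L-Taylor}. We may assume that $\sqrt\hbar\le\rho/2$. Otherwise $M^2\delta\ge M^2\hbar\ge\theta^2/4$, and (\ref{Stab}) follows from $\cE_Q\le1$. In Steps 1 to 4, the trajectory $Z(t)$, $0\le t\le T$, is fixed.

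\subsection{Step 1: a Velocity Field Attached to the Classical Trajectory}

Let $G:=\{k\hbox{ s.t. }e_k^*\le M\}$. For $k\in G$ and at all times,
$$
|\xi_k|\le M^{1/2}\,,\qquad|x_k-x_l|\ge r\hbox{ for every }l\ne k\,,\qquad|\dot\xi_k|\le AM/r\,.
$$
Set $f_k:=-\sum_{l\in G\setminus\{k\}}\nabla V(x_k-x_l)$. By (\ref{HypV}), $|f_k|\le CM/r$ and $|\dot f_k|\le C\Gamma M/r$. By (\ref{Sep}), each $l\notin G$ contributes at most $CM/r$ to $\sum_{k\in G}|f_k-\dot\xi_k|$. Since $(M/r)^2=\Gamma^2M$, it follows that
\be\label{Consist}
\sum_{k\in G}|f_k-\dot\xi_k|^2\le C\Gamma^2M(N-|G|)\,.
\ee

For $k\in G$, let $B_k$ be the closed ball of radius $\rho$ centered at $x_k(t)$. Fix an even function $\chi\in C_c^\infty(B(0,2))$ with $0\le\chi\le1$ and $\chi=1$ on $B(0,1)$. The functions $\chi_k(t,y):=\chi((y-x_k(t))/\rho)$ have disjoint supports. Define
$$
u:=\sum_{k\in G}\chi_k\xi_k\,,\quad g:=\sum_{k\in G}\chi_kf_k\cdot(y-x_k)\,,\quad q:=\rho^2+\sum_{k\in G}\chi_k(|y-x_k|^2-\rho^2)\,.
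$$
One has $q=|y-x_k|^2$ on $B_k$, and $\rho^2\le q\le4\rho^2$ outside these balls. Besides, $|\nabla q|^2\le Cq$.

For $Y\in\bT^N$, set
$$
P(Y):=\Gamma^2\sum_jq(y_j)\,,\qquad S(Y):=\sum_{i<j}|y_i-y_j|^{-p}\one_{|y_i-y_j|<r/2}\,.
$$
In each ball $B_k$ that meets $Y$, select one point of $Y$, called a \emph{representative}. The other points of $Y$ are called \emph{extra}, and their number is denoted by $m(Y)$. Then
\be\label{Count}
m=(N-|G|)+\#\{\hbox{empty balls}\}\,,\qquad Mm\le\theta^{-2}P+(2\theta)^pS\,.
\ee
For the inequality, note that a point outside the balls contributes at least $\Gamma^2\rho^2=\theta^2M$ to $P$. Two points in the same ball contribute at least $(2\theta)^{-p}M$ to $S$.

\subsection{Step 2: the Modulated Energy}

For a symmetric function $W(y,y')$, set
$$
\begin{aligned}
\cR[W](Y):={}&\sum_{i<j}W(y_i,y_j)-\sum_{k<l,\ k,l\in G}W(x_k,x_l)\\
&-\sum_j\sum_{k\in G}\chi_k(y_j)(y_j-x_k)\cdot\sum_{l\in G\setminus\{k\}}\nabla_1W(x_k,x_l)\,.
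\end{aligned}
$$
For $W(y,y')=V(y-y')$, this is $\cR[V]=U(Y)-U(X_G)+\sum_jg(y_j)$, where $X_G:=(x_k)_{k\in G}$.

\begin{Lem}\label{L-Taylor}
One can choose $\theta$ and $M_0$ so that the following holds.

\noindent
(a) Assume that $|W(y,y')|\le\Lambda\omega(y-y')$ for all $y\ne y'$. Assume also that $W$ is of class $C^2$ on $B_k\times B_l$ for $k\ne l$, with $|\nabla^iW|\le\Lambda r^{-i}\omega(x_k-x_l)$ there for $i=1,2$. Then $|\cR[W]|\le C\Lambda(P+S)$.

\noindent
(b) One has $\cR[V]\ge\frac1{2A}S-CP$.
\end{Lem}

\begin{proof}
In this proof, constants are independent of $\theta$. Write $\cR[W]=\cR'+\cR''$, where $\cR''$ is the sum of $W(y_i,y_j)$ over the pairs containing an extra point.

For each pair of representatives $y_i\in B_k$ and $y_j\in B_l$, the quantity $\cR'$ contains the first order Taylor remainder of $W$ at $(x_k,x_l)$. This remainder is bounded by $C\Lambda r^{-2}\omega(x_k-x_l)(q(y_i)+q(y_j))$. By (\ref{Sep}), these bounds add up to at most $C\Lambda P$. Every other term of $\cR'$ involves the center of an empty ball, or is the linear term of an extra point. By (\ref{Sep}) again, each empty ball and each extra point contributes at most $C\Lambda M$. In view of (\ref{Count}),
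\be\label{R1}
|\cR'|\le C\Lambda(P+Mm)\,.
\ee

To estimate $\cR''$, tile $\bT$ with equal cubes $I$ whose diameter lies between $r/8$ and $r/4$. Representatives are at mutual distance at least $3r/4$, so that each cube contains at most one of them. If $m_I$ is the number of extra points in $I$, then $\sum_Im_I^2\le m+2S/M$. For an even function $h\ge0$, let $h_{IJ}$ be the supremum of $h$ on $I-J$. Then
\be\label{R2}
\sum_{i\ \mathrm{extra}}\sum_{j\ne i}h(y_i-y_j)\le\sum_{I,J}h_{IJ}m_I(m_J+1)\le2\Big(m+\frac SM\Big)\max_I\sum_Jh_{IJ}\,.
\ee
As in (\ref{Sep}), the maximum is at most $CM$ if $h=\omega\one_{|x|\ge r/2}$, and at most $Cr^{-d}$ if $h=\kappa$.

The first choice of $h$ gives $|\cR''|\le C\Lambda(S+Mm)$. With (\ref{R1}) and (\ref{Count}), this proves (a) for any fixed $\theta$.

By (\ref{HypV}), the function $V(y-y')$ satisfies the assumptions of (a) with $\Lambda=C$. Every pair at distance less than $r/2$ contains an extra point, and $V\ge A^{-1}\omega-C\kappa$. The second choice of $h$ therefore gives $\cR''\ge A^{-1}S-Cr^{-d}(m+S/M)$. Using (\ref{R1}), (\ref{Count}) and $r^{-d}\le M$, we obtain
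$$
\cR[V]\ge\big(A^{-1}-Cr^{p-d}-C(2\theta)^p\big)S-C\theta^{-2}P\,.
$$
Choosing $\theta$ small and $M_0$ large proves (b).
\end{proof}

From now on $\theta$ is fixed. Set $\pi_j:=\eta_j-u(t,y_j)$, and define two quadratic forms on $\cV$ by
$$
\cK(t):=\tfrac12\sum_j|\pi_j|^2+\cR[V]+\lambda P\,,\qquad\cD(t):=\sum_j|\pi_j|^2+P+S\,.
$$
By Lemma \ref{L-Taylor}, we can fix the constant $\lambda$ so large that
\be\label{Equiv}
c\,\cD\le\cK\le C\cD\,.
\ee

\subsection{Step 3: a Differential Inequality for the Modulated Energy}

Let $\psi(t)$ be a normalized solution of (\ref{Schr}) with $\psi(0)\in\cV$. We write $\la B\ra:=\mathrm{Re}\la\psi(t)|B\psi(t)\ra$, in the sense of forms. Set
$$
D_t:=\partial_t+u\cdot\nabla\,,\qquad W_u(y,y'):=(u(y)-u(y'))\cdot\nabla V(y-y')\,.
$$

\begin{Lem}\label{L-Balance}
If the scalar function $v(t,y)$ is $C^1$ in $t$ with values in $C^\infty(\bT)$, then
\be\label{Mass}
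\frac d{dt}\la v(y_j)\ra=\la D_tv(y_j)+\nabla v(y_j)\cdot\pi_j\ra\,.
\ee
Moreover
\be\label{Mom}
\begin{aligned}
\frac d{dt}\Big\la\tfrac12\sum_j|\pi_j|^2+U(Y)\Big\ra={}&\sum_{i<j}\la W_u(y_i,y_j)\ra-\sum_j\la D_tu(y_j)\cdot\pi_j\ra\\
&+\sum_j\big\la\tfrac14\hbar^2\Delta\Div u(y_j)-\pi_j\cdot\nabla u(y_j)\pi_j\big\ra\,.
\end{aligned}
\ee
\end{Lem}

\begin{proof}
One has $\psi\in C(\bR;\cV)\cap C^1(\bR;\cV')$. Multiplication by a smooth function preserves $\cV$ and commutes with $U$, which gives (\ref{Mass}).

Next we justify the momentum balance for a smooth field $u$ independent of $t$:
\be\label{Virial}
\frac d{dt}\sum_j\la u(y_j)\cdot\eta_j\ra=\sum_j\big\la\eta_j\cdot\nabla u(y_j)\eta_j-\tfrac14\hbar^2\Delta\Div u(y_j)\big\ra-\sum_{i<j}\la W_u(y_i,y_j)\ra\,.
\ee
Let $\mathsf T_s$ be the unitary group generated by $\sum_j(u(y_j)\cdot\nabla_{y_j}+\frac12\Div u(y_j))$. It moves all the particles by the same diffeomorphism of $\bT$, and is therefore bounded on $\cV$, locally uniformly in $s$. Let $\mathsf h$ be the form of $\cH$, and set $\mathsf h_s:=\mathsf h(\mathsf T_s\cdot,\mathsf T_s\cdot)$. Then
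$$
\frac d{dt}\la\psi|\mathsf T_s\psi\ra=\frac i\hbar(\mathsf h_s-\mathsf h)(\mathsf T_{-s}\psi,\psi)\,.
$$
After a change of variables, the kinetic part of $\mathsf h_s$ has smooth coefficients. Its potential part is $U$ composed with the flow of $-u$. By (\ref{HypV}), the first two $s$-derivatives of that potential are bounded by a multiple of $\sum_{i<j}\omega(y_i-y_j)$. Hence $(\mathsf h_s-\mathsf h)/s$ converges in norm on $\cV\times\cV$ as $s\to0$, and differentiating the coefficients identifies the limit with the form on the right side of (\ref{Virial}). Besides, $\mathsf T_{-s}\psi\to\psi$ weakly in $\cV$. Integrating the last identity in $t$, dividing by $s$ and letting $s\to0$ proves (\ref{Virial}).

For a time-dependent field, one adds $\sum_j\la\partial_tu(y_j)\cdot\eta_j\ra$ to the right side of (\ref{Virial}). Finally,
\be\label{Expand}
\Big\la\tfrac12\sum_j|\pi_j|^2+U\Big\ra=\la\cH\ra-\sum_j\la u(y_j)\cdot\eta_j\ra+\tfrac12\sum_j\la|u(y_j)|^2\ra\,.
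\ee
The first term is constant. Differentiating the others by (\ref{Virial}) and (\ref{Mass}), and substituting $\eta_j=\pi_j+u(y_j)$, we arrive at (\ref{Mom}).
\end{proof}

Since $u=\xi_k$ on $B_k$, one has
$$
\sum_{k<l,\ k,l\in G}W_u(x_k,x_l)=\frac d{dt}U(X_G)\,,\qquad\sum_{l\in G\setminus\{k\}}\nabla_1W_u(x_k,x_l)=-\dot f_k\,.
$$
Lemma \ref{L-Balance} with $v=g+\lambda\Gamma^2q$ therefore yields
$$
\begin{aligned}
\frac d{dt}\la\cK\ra={}&\la\cR[W_u]\ra+\sum_j\la v_0(y_j)\ra+\sum_j\la v_1(y_j)\cdot\pi_j\ra\\
&+\sum_j\big\la\lambda\Gamma^2\nabla q(y_j)\cdot\pi_j-\pi_j\cdot\nabla u(y_j)\pi_j+\tfrac14\hbar^2\Delta\Div u(y_j)\big\ra\,,
\end{aligned}
$$
where
$$
v_0:=D_tg-\sum_{k\in G}\chi_k\dot f_k\cdot(y-x_k)+\lambda\Gamma^2D_tq\,,\qquad v_1:=\nabla g-D_tu\,.
$$
We bound the four terms in turn.

First, $|\nabla^iu|\le CM^{1/2}r^{-i}$ for $i\le3$, so that $|u(y)-u(y')|\le C\Gamma\min(1,|y-y'|)$. Also $W_u=(\xi_k-\xi_l)\cdot\nabla V(y-y')$ on $B_k\times B_l$. By (\ref{HypV}), Lemma \ref{L-Taylor} (a) applies with $\Lambda=C\Gamma$, and $|\cR[W_u]|\le C\Gamma(P+S)$.

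Second, $v_0$ vanishes on the balls $B_k$, because $D_t(y-x_k)=0$ there. Elsewhere,
$$
|v_0|\le CM^{1/2}(M/r+\Gamma^2r)\le C\Gamma M\le C\Gamma^3q\,.
$$
Hence $\sum_j|v_0(y_j)|\le C\Gamma P$.

Third, $v_1=f_k-\dot\xi_k$ on $B_k$, and $|v_1|\le CM/r$ everywhere. We use (\ref{Consist}) for the representatives and the uniform bound for the extra points. With (\ref{Count}), this gives
$$
\sum_j|v_1(y_j)|^2\le C\Gamma^2Mm\le C\Gamma^2(P+S)\,.
$$
By the Cauchy-Schwarz inequality, the third term is at most $C\Gamma\la\cD\ra$.

Fourth, $|\nabla q|^2\le Cq$, $|\nabla u|\le C\Gamma$ and $|\Delta\Div u|\le C\Gamma r^{-2}$. The last sum is thus at most $C\Gamma(\la\cD\ra+N\hbar^2r^{-2})$.

By (\ref{Equiv}), we have proved that $\frac d{dt}\la\cK\ra\le C\Gamma(\la\cK\ra+N\hbar^2r^{-2})$. Since $r^{-2}\le M$, Gronwall's lemma gives
\be\label{Gron}
\la\cD\ra(t)\le Ce^{C\Gamma t}\big(\la\cK\ra(0)+M\hbar^2N\big)\,.
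\ee

\subsection{Step 4: from the Modulated Energy to the Cost}

Let $Z'$ be distributed according to the Husimi transform of $\psi(t)$. Match each representative of $X'$ with the center of its ball, and match the extra points arbitrarily. This shows that
$$
N\fd(Z(t),Z')^2\le\sum_j\big(q(x'_j)+|\xi'_j-u(x'_j)|^2\big)+m(X')\,.
$$
Since $\sqrt q$ is Lipschitz continuous, (\ref{H1}) gives $q(x'_j)\le2q(y_j)+C\hbar$. Since $\sqrt\hbar\le\rho/2$, the points $x'_j$ and $y_j$ lie in the same ball whenever $q(y_j)\le\rho^2/4$. Therefore
$$
m(X')\le m(Y)+\#\{j\hbox{ s.t. }q(y_j)>\rho^2/4\}\le C(P(Y)+S(Y))\,.
$$
We take expectations, and use (\ref{H2}), (\ref{Gron}) and $1\le\Gamma\le M$. The result is
\be\label{Path}
\la c_\hbar(Z(t))\ra(t)\le Ce^{C\Gamma t}\big(N^{-1}\la\cK\ra(0)+M^2\hbar\big)\,.
\ee
By linearity, (\ref{Path}) holds for every mixed state of finite energy. In particular it holds for the state $Q(Z)$, for $F^{in}$-a.e. $Z$.

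\subsection{Step 5: Conclusion}

It remains to show that
\be\label{Init}
\frac1N\int\Tr(\cK(0)Q(Z))F^{in}(dZ)\le C\big(M^2\delta+\tau_T(M)\big)\,.
\ee

In case (a), the permuted copies of $\bigotimes_k\phi^{s_k}_{z_k}$ have disjoint supports. The form $\cD$ is local and invariant under permutations, so it is enough to evaluate it on this product. If $k\in G$, then $s_k=\sqrt\hbar$ and the $k$-th packet is supported in $B_k$. It contributes at most $C\Gamma^2\hbar$ to $\sum_j|\pi_j|^2+P$. If $k\notin G$, its contribution is at most
$$
C(|\xi_k|^2+M+\hbar^2s_k^{-2})\le Ce_k^*\,.
$$
On the support of the product, $|y_k-y_l|\ge\frac12|x_k-x_l|$. Hence only indices outside $G$ contribute to $S$, and $S\le2^p\sum_{k\notin G}e^*_k$. Together with (\ref{Equiv}), these bounds prove (\ref{Init}).

In case (b), consider the symbol
$$
b(x,\xi):=-u(x)\cdot\xi+\tfrac12|u(x)|^2+g(x)+\lambda\Gamma^2q(x)
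$$
at time $0$. It satisfies
$$
|b(z)-b(z')|\le CM^2\min(1,|z-z'|)(1+|\xi|+|\xi'|)\,.
$$
Set $J(Z):=1+N^{-1}(|\Xi|^2+\sum_j\Tr(|\eta_j|^2Q(Z)))$. We expand $\cK(0)$ by (\ref{Expand}), and replace the one-body terms with the mean of $\sum_jb(z'_j)$ under $\widetilde W_\hbar[Q(Z)]$. By (\ref{H1}) and (\ref{H3}), the error is at most $CM^2N\sqrt{\hbar J}$. Next we replace $Z'$ with $Z$, using an optimal matching, the Cauchy-Schwarz inequality, and (\ref{H2}) for the zero field. This gives
$$
\Tr(\cK(0)Q)\le\Tr(\cH Q)-U(X_G)+\sum_kb(z_k)+CM^2NJ^{1/2}\big(\sqrt\hbar+\Tr(c_\hbar Q)^{1/2}\big)\,.
$$
One has $b(z_k)=-\frac12|\xi_k|^2$ for $k\in G$. For $k\notin G$, the point $x_k$ lies outside the supports of the $\chi_l$, so that $b(z_k)=\lambda\theta^2M\le Ce_k^*$. Consequently
$$
-U(X_G)+\sum_kb(z_k)\le-\bH(Z)+C\sum_{k\notin G}e_k^*\,.
$$
By (\ref{Stable}), $\int J\,dF^{in}\le C$. Integrating in $Z$ and using the Cauchy-Schwarz inequality once more proves (\ref{Init}). The theorem follows from (\ref{Path}) and (\ref{Init}).

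\section{Proof of Theorem \ref{T-Eq}}

In the rest of the paper, $\bE$ is the expectation under $F^{in}$.

\subsection{Step 1: an Exponential Moment at Fixed Time}

Set $U_k:=\sum_{l\ne k}V(x_k-x_l)$. Given the other positions, $x_k$ has a density proportional to $e^{-\beta U_k}$. Since $N\le KL^d$, there is a constant $r_0>0$ such that the points at distance at least $r_0$ from all other particles fill at least half of $\bT$. The average of $U_k$ over this set is at most $C$. By Jensen's inequality, $\int e^{-\beta U_k}dx_k\ge cL^d$, and therefore
$$
\bE[e^{\beta U_k}h(x_k)]\le CL^{-d}\int_\bT h\,dx\qquad\hbox{ for all }h\ge0\,.
$$
Fix $a\in\bL$, and define
$$
\zeta_a:=\ln\Big(e+\sum_k\frac{e^{\beta U_k}}{(1+|x_k-a|)^{d+1}}\Big)\,,\qquad w(x):=\zeta_a+\ln(1+|x-a|)\,.
$$
Then $\bE e^{\zeta_a}\le C$ and $U_k\le Cw(x_k)$ for all $k$. The weight satisfies
\be\label{Slow}
1\le w(x')\le w(x)+\ln(1+|x-x'|)\,.
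\ee

We claim that $\Theta:=\max_kd_k^{-p}/w(x_k)$ is bounded by a constant. The particles within distance $\sqrt d$ of a point $x$ are at mutual distance at least $c(\Theta w(x))^{-1/p}$. Thus $n_b\le C(\Theta w(b))^{d/p}$ for all $b\in\bL$, and (\ref{Slow}) implies that
\be\label{KappaSum}
\sum_l\kappa(x_k-x_l)\le C(\Theta w(x_k))^{d/p}\qquad\hbox{ for all }k\,.
\ee
Let $k$ realize the maximum $\Theta$. If $d_k=1$, then $\Theta\le1$. Otherwise
$$
Cw(x_k)\ge U_k\ge A^{-1}\Theta w(x_k)-C(\Theta w(x_k))^{d/p}\,,
$$
and the claim follows because $d<p$ and $w\ge1$.

By (\ref{Sep}) and (\ref{KappaSum}), every particle in $\square_a$ now satisfies $\sum_{l\ne k}\omega(x_k-x_l)\le C\zeta_a$. There are at most $C\zeta_a$ such particles. The velocities are Gaussian and independent of the positions. Summing over $a$, we find a constant $c_0>0$ such that
\be\label{ExpMom}
\bE\sum_ke^{2c_0e_k}\le CL^d\le CN\,.
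\ee

\subsection{Step 2: Conclusion}

Along the flow, $e_k$ is locally Lipschitz continuous, with
$$
|\dot e_k|\le C(1+e_k)^{1/p}\sum_{l\ne k}\omega(x_k-x_l)(|\xi_k|+|\xi_l|)\,.
$$
For $l\ne k$, the velocity $\xi_l$ is independent of $(X,\xi_k)$. Hence
$$
\bE[|\dot e_k|e^{c_0e_k}]\le C\bE[(1+e_k)^2e^{c_0e_k}]\le C\bE e^{2c_0e_k}\,.
$$
The Gibbs measure is invariant under the flow, so (\ref{ExpMom}) gives
$$
\bE\sum_ke^{c_0e_k^*}\le\bE\sum_k\big(1+c_0T|\dot e_k|\big)e^{c_0e_k}\le C(1+T)N\,.
$$
Therefore $\tau_T(M)\le C(1+T)e^{-c_0M/2}$. Theorem \ref{T-Eq} follows from (\ref{Stab}) with $T=t$ and $M=\max(1,2/c_0)\ell$, since $e^{-\ell}\le\delta$.

\section{Proof of Theorem \ref{T-Neq}}

\subsection{Step 1: the Local Energy Inequality}

Write $V=V_1+V_2$, where $V_1(x):=\chi(2x)(V(x)+A)$. The function $V_1$ is nonnegative and supported in $|x|\le1$. It satisfies $V_1\ge A^{-1}|x|^{-p}$ for $|x|\le\frac12$, and
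$$
|x||\nabla V_1|\le C(V_1+1)\,,\qquad|\nabla V_2|\le C\kappa\,.
$$
Let $(\varphi_a)_{a\in\bL}$ be a smooth partition of unity made of translates of one function, with $\varphi_a$ supported in $a+(-1,1)^d$ and $\varphi_a\ge c$ on $\square_a$. Set
$$
h_k:=1+\tfrac12|\xi_k|^2+\tfrac12\sum_{l\ne k}V_1(x_k-x_l)\,,\quad H_a:=\sum_k\varphi_a(x_k)h_k\,,\quad H_\cA:=\sum_{a\in\cA}H_a\,.
$$
By (\ref{Super}) and $p\ge2d$, one has $n_a^3\le CH_a$.

We write $a\approx b$ if the sup-norm distance between $a,b\in\bL$ is at most $2$. For $v:\bL\to\bR$, let $\osc_av:=\max_{b\approx a}|v_b-v_a|$. Finally, let $\Sigma_a:=\sum_b\kappa(a-b)H_b$.

\begin{Lem}
For every $v:\bL\to\bR$ and every solution of (\ref{Newton}),
\be\label{LE}
\Big|\frac d{dt}\sum_av_aH_a\Big|\le C\sum_a(\osc_av)H_a^{3/2}+C\sum_a|v_a|\Sigma_a\,.
\ee
\end{Lem}

\begin{proof}
Set $\tilde v:=\sum_av_a\varphi_a$. The derivative in (\ref{LE}) equals
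$$
\begin{aligned}
\sum_k\nabla\tilde v(x_k)\cdot\xi_kh_k&-\tfrac14\sum_{k\ne l}(\tilde v(x_k)-\tilde v(x_l))(\xi_k+\xi_l)\cdot\nabla V_1(x_k-x_l)\\
&-\sum_{k\ne l}\tilde v(x_k)\xi_k\cdot\nabla V_2(x_k-x_l)\,.
\end{aligned}
$$
One has $|\nabla\tilde v|\le C\osc_av$ on $a+[-\frac32,\frac32]^d$. Hence the particles in $\square_a$ contribute at most $C(\osc_av)H_a^{3/2}$ to the first sum.

In the second sum, only equal or adjacent cubes $\square_a,\square_b$ interact. Name them so that $H_a\ge H_b$. Their contribution is at most
$$
C(\osc_av)H_a^{1/2}(H_a+n_an_b)\le C(\osc_av)H_a^{3/2}\,.
$$

In the third sum, the particles $x_k\in\square_a$ contribute at most $C\sup_{\square_a}|\tilde v|$ times
$$
(n_aH_a)^{1/2}\sum_b\kappa(a-b)n_b\le C\sum_b\kappa(a-b)H_a^{2/3}H_b^{1/3}\le C\Sigma_a\,.
$$
Since $\Sigma_a\le C\Sigma_b$ whenever $a\approx b$, this proves (\ref{LE}).
\end{proof}

\subsection{Step 2: the Initial Energy of Connected Sets}

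Two sites are adjacent if their sup-norm distance is $1$. There are at most $C^n$ connected sets of $n$ sites containing a given site. By (\ref{Ruelle}), applied to $\cA$ together with its adjacent sites, $\bE e^{c_1H_\cA(0)}\le e^{C|\cA|}$ for some $c_1>0$. Fix $a\in\bL$, and now define
$$
\zeta_a:=\ln\Big(e+\sum_{\cA}\frac{e^{c_1H_\cA(0)-K_0|\cA|}}{(1+\dist(a,\cA))^{d+1}}\Big)\,,\qquad w(x):=\zeta_a+\ln(1+|x-a|)\,,
$$
where $\cA$ runs through the nonempty connected sets. If the constant $K_0$ is large enough, $\bE e^{\zeta_a}\le C$. The weight $w$ satisfies (\ref{Slow}). Writing $w(\cA):=\min_\cA w$, we obtain a constant $K_1\ge1$ such that
\be\label{Animal}
H_\cA(0)\le K_1(|\cA|+w(\cA))\qquad\hbox{ for every connected }\cA\,.
\ee
In Steps 3 and 4, we deduce from (\ref{Slow}), (\ref{LE}) and (\ref{Animal}) that
\be\label{Goal}
H_b(t)\le C_Tw(b)\qquad\hbox{ for all }b\in\bL\hbox{ and }0\le t\le T<T_*\,.
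\ee
Both steps are deterministic, and their constants do not depend on $\zeta_a$.

\subsection{Step 3: Short Times in Any Dimension}

The function
$$
\Theta(t):=\max_{0\le s\le t}\ \max_{\cA\ \mathrm{connected}}\frac{H_\cA(s)}{|\cA|+w(\cA)}
$$
is continuous, and $\Theta(0)\le K_1$. Let $\Lambda>K_1$ be a large constant, and set $T_*:=\Lambda^{-3/2}$. We assume that $t\le T_*$ and $\Theta(t)\le\Lambda$, and we prove that $\Theta(t)\le\Lambda/2$. By continuity, this implies that $\Theta(T_*)\le\Lambda$, which gives (\ref{Goal}).

Set $H_b^*:=\max_{0\le s\le t}H_b(s)$, and call the site $b$ \emph{hot} if $H_b^*>\Lambda$. Start from a connected set $\cA$. Whenever the neighborhood $\{b'\approx b\}$ of a hot site $b$ meets the current set, add this whole neighborhood to it. The process ends with a connected set $\cB\supset\cA$ such that
\be\label{SizeB}
|\cB|\le|\cA|+5^d\#\{\hbox{hot sites of }\cB\}\,,\qquad\osc_b\one_\cB=0\hbox{ for every hot }b\,.
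\ee
Set $\sigma:=|\cB|+w(\cA)$. The translates of $\cB$ are connected, so (\ref{Slow}) gives, for $s\le t$,
\be\label{Source}
\sum_{b\in\cB}\Sigma_b(s)=\sum_{z\in\bL}\kappa(z)H_{\cB+z}(s)\le\Lambda\sum_{z\in\bL}\kappa(z)\big(\sigma+\ln(1+|z|)\big)\le C\Lambda\sigma\,.
\ee
We apply (\ref{LE}) with $v=\one_\cB$. At most $5^d|\cB|$ sites contribute to the first sum, and none of them is hot. Hence
\be\label{EnergyB}
H_\cB(s)\le K_1\sigma+Ct(\Lambda^{3/2}+\Lambda)\sigma\le K_2\sigma\qquad\hbox{ for }s\le t\,,
\ee
with $K_2$ independent of $\Lambda$.

It remains to count the hot sites of $\cB$. Call a hot site $b$ a \emph{peak} if $H_{b'}^*\le2H_b^*$ for all $b'\approx b$. We claim that every peak satisfies
\be\label{Peak}
\mu_b:=\frac{H_b(0)}\Lambda+\frac1{\Lambda^{1/2}}\int_0^tH_b\,ds+\frac1\Lambda\int_0^t\Sigma_b\,ds\ge c\Big(\frac{H_b^*}\Lambda\Big)^{1/2}\,.
\ee
This is clear if $H_b(0)\ge H_b^*/2$. Otherwise, there is an interval $I\subset[0,t]$ on which $H_b$ goes from $H_b^*/2$ to $H_b^*$ while remaining at least $H_b^*/2$. By (\ref{LE}) with $v=\one_{\{b\}}$,
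$$
\tfrac12H_b^*\le C|I|(H_b^*)^{3/2}+C\int_0^t\Sigma_b\,ds\,.
$$
Thus either $\int_0^t\Sigma_b\,ds\ge cH_b^*$, or $|I|\ge c(H_b^*)^{-1/2}$. In the second case, $\int_IH_b\,ds\ge c(H_b^*)^{1/2}$. Both cases give (\ref{Peak}).

From a hot site $b\in\cB$ which is not a peak, move to a site $b'\approx b$ with $H^*_{b'}>2H^*_b$, and repeat until a peak is reached. By construction, this path stays in $\cB$. A path ending at the peak $b$ has at most $\log_2(H_b^*/\Lambda)$ steps. The number of hot sites leading to $b$ is therefore at most
$$
\big(1+4\log_2(H_b^*/\Lambda)\big)^d\le C(H_b^*/\Lambda)^{1/2}\le C\mu_b\,.
$$
Using (\ref{Source}), (\ref{EnergyB}) and $t\le\Lambda^{-3/2}$, we conclude that
$$
\#\{\hbox{hot sites of }\cB\}\le C\sum_{b\in\cB}\mu_b\le CK_2\sigma/\Lambda\,.
$$
If $\Lambda$ is large enough, (\ref{SizeB}) now gives $\sigma\le2(|\cA|+w(\cA))$. Since $H_\cA\le H_\cB$, the bound (\ref{EnergyB}) shows that $\Theta(t)\le2K_2$. This is at most $\Lambda/2$ if $\Lambda\ge4K_2$, as required.

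\subsection{Step 4: All Times in Dimension $d\le2$}

Let $T>0$ be arbitrary, and set
$$
\nu(t):=\max_{0\le s\le t}\max_{b\in\bL}\Big(\frac{H_b(s)}{w(b)}\Big)^{1/2}\,,\qquad y(t):=e+\int_0^t\nu\,ds\,.
$$
Fix $t\le T$ and $b\in\bL$. We apply (\ref{LE}) with
$$
v_{b'}:=(1+|b'-b|/D)^{-\gamma}\,,\qquad D:=\varrho\,w(b)^{1/2}\,,\qquad\varrho:=y(t)\ln y(t)\,.
$$
One has $\osc_{b'}v\le Cv_{b'}/(D+|b'-b|)$. Also $\sum_z\kappa(b'-z)v_z\le Cv_{b'}$. This is obvious if $|b'-b|\le D$. Otherwise, the sites with $|z-b|\ge|b'-b|/2$ satisfy $v_z\le2^\gamma v_{b'}$, and the remaining ones contribute at most $CD^d|b'-b|^{-\gamma}\le Cv_{b'}$.

By (\ref{Slow}), $w(b')\le w(b)(2+\ln(1+|b'-b|/w(b)^{1/2}))$. Hence
$$
\frac{w(b')^{1/2}}{D+|b'-b|}\le\sup_{x\ge0}\frac{(2+\ln(1+x))^{1/2}}{\varrho+x}\le\frac{C(\ln\varrho)^{1/2}}\varrho\le\frac C{y(t)}\,.
$$
For $s\le t$, the inequality (\ref{LE}) thus becomes
$$
\frac d{ds}\sum_{b'}v_{b'}H_{b'}\le C\Big(1+\frac{\nu(s)}{y(t)}\Big)\sum_{b'}v_{b'}H_{b'}\,.
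$$
Applying (\ref{Animal}) to the cubes of radius $2^jD$ centered at $b$, for $j\ge0$, bounds the initial value of this sum by $C(D^d+w(b))$. Since $d\le2$, this is at most $C\varrho^2w(b)$. By Gronwall's lemma, $H_b(s)\le C_T\varrho^2w(b)$ for all $s\le t$. As $b$ is arbitrary,
$$
\dot y(t)=\nu(t)\le C_T\,y(t)\ln y(t)\,.
$$
Hence $y$ and $\nu$ are bounded on $[0,T]$ by a constant $C_T$. This proves (\ref{Goal}) with $T_*=\infty$.

\subsection{Step 5: Conclusion}

If $x_k\in\square_b$, then $e_k\le C\Sigma_b$. By (\ref{Goal}) and (\ref{Slow}), we have therefore
$$
e_k(Z(t))\le C_T\big(\zeta_a+\ln(1+|x_k(t)-a|)\big)\qquad\hbox{ for all }a\in\bL\,,\hbox{ all }k\hbox{ and }t\le T\,.
$$
Assign each particle $k$ to a site $a$ such that $x_k\in\square_a$ at a time when $e_k=e_k^*$. Then $e_k^*\le C_T\zeta_a$. Moreover $|\dot x_k|\le C_T(\zeta_a+|x_k-a|)$ on $[0,T]$, so this particle started within distance $C_T\zeta_a$ of $a$. By (\ref{Animal}), at most $C_T\zeta_a^d$ particles are assigned to $a$. Since $\bE e^{\zeta_a}\le C$ and $L^d\le KN$,
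$$
\tau_T(M)\le\frac{C_T}N\sum_{a\in\bL}\bE\big[\zeta_a^{d+1}\one_{C_T\zeta_a>M}\big]\le C'_Te^{-M/C'_T}
$$
for some $C'_T\ge1$. Theorem \ref{T-Neq} follows from (\ref{Stab}) with $M=C'_T\ell$.

\end{document}
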